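\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsubsection]{Definition}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\qexp}{qexp}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\kg}{\mathfrak g}
\newcommand{\km}{\mathfrak m}
\newcommand{\kh}{\mathfrak h}
\newcommand{\kl}{\mathfrak l}
\newcommand{\kt}{\mathfrak t}
\newcommand{\kz}{\mathfrak z}
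\newcommand{\ka}{\mathfrak a}
\newcommand{\kb}{\mathfrak b}
\newcommand{\kc}{\mathfrak c}
\newcommand{\kv}{\mathfrak v}
\newcommand{\kC}{\mathfrak C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\pD}{{}^p\mathcal D}
\newcommand{\La}{\Lambda}
\newcommand{\g}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\bql}{\overline{\mathbb Q}_\ell}

\title{The Fourier transform on loop Lie algebras has finite perverse amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}\textbf{Abstract:}\end{center}
We prove that the Fourier transform of equivariant $\ell$-adic sheaves on a loop Lie algebra has finite amplitude for the perverse $t$-structure of Bouthier--Kazhdan--Varshavsky, with a bound depending only on the group. Thus character sheaves of arbitrary depth, obtained as transforms of perverse sheaves on thickened orbits, are perverse up to a uniformly bounded error and are determined by their restriction to the regular semisimple locus. We also bound their fibers by the discriminant. These are geometric forms of Harish-Chandra's regularity and boundedness theorems. An error term is unavoidable: for a simply connected almost simple group, the amplitude is at least the rank.

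\section{Introduction}

\subsection{Preamble}

\subsubsection{Perversity in affine Springer theory}
Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p>0$, with Lie algebra $\kg$ and Weyl group $W$. The character sheaves on $\kg$ are the Fourier transforms of the simple equivariant perverse sheaves supported on the closure of one orbit \cite{Lus,Mi}. They are all perverse for a single reason: the Fourier transform is $t$-exact \cite{La}.

Now put $F=k((t))$ and consider the loop group $\cL G$ acting on $\cL\kg$. Let $\kC\subset\cL\kg$ be the locus of compact elements, and let a subscript $\bullet$ indicate the generically regular semisimple part. Bouthier, Kazhdan and Varshavsky \cite{BKV} glued a perverse $t$-structure on $[\kC_\bullet/\cL G]$ from the root valuation strata, and proved that the affine Grothendieck--Springer sheaf is perverse. Bouthier \cite{Bo} extended this to all sheaves induced from local systems on an Iwahori subalgebra. He also obtained the perversity of derived coinvariants under a conjecture, which was removed in \cite{BKV2}. All these results rest on the smallness of the affine Grothendieck--Springer map.

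\subsubsection{Character sheaves of arbitrary depth}
Ng\^o and Yun \cite{NY} have proposed to define character sheaves on $\cL\kg$ in general as Fourier transforms of sheaves supported on thickened orbits. This raises the question of what remains of $t$-exactness on $[\cL\kg/\cL G]$.

The question does not reduce to finite dimension. The $t$-structure of \cite{BKV} differs from the one inherited from the vector space $\cL\kg$ by shifts involving dimensions of affine Springer fibers, which are unbounded. Moreover, it lives on the regular semisimple locus, which the Fourier transform has no evident reason to respect. We show that exactness fails, but only by an amount depending on $G$.

\subsection{Finiteness of the amplitude}
We assume throughout that $p>2h$, where $h$ is the largest Coxeter number of a simple factor of $G$. This is the hypothesis needed for the flatness theorem of \cite{BKV} (see \cite[0.3]{BKV2}). Let $r$ be the semisimple rank of $G$.

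We denote by $\Phi$ the Fourier transform of $\cD([\cL\kg/\cL G])$, normalized so as to be $t$-exact for a torus (\S\ref{fourier}). We extend the $t$-structure of \cite{BKV} to this category as follows (\S\ref{tstr}). An object lies in $\pD^{\ge0}$ if it is the direct image of its restriction to $\cL\kg_\bullet$ and satisfies the inequalities of \cite{BKV} on all root valuation strata, compact or not.

\begin{thm}\label{A}
There is an integer $C$, at most an absolute constant times $r\dim G$, such that
\[
\Phi(\pD^{\ge0})\subset\pD^{\ge-C}\qquad\text{and}\qquad\Phi(\pD^{\le0})\subset\pD^{\le C}.
\]
\end{thm}

No assumption is made on depth, support or constructibility. The following is immediate.

\begin{cor}
The Fourier transform of a perverse sheaf on $[\cL\kg/\cL G]$ is the direct image of its restriction to $\cL\kg_\bullet$, and its perverse cohomology lies in degrees $[-C,C]$. The functor $\Phi$ induces an autoequivalence of the category of bounded complexes on $[\cL\kg_\bullet/\cL G]$.
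\end{cor}

This applies in particular to every perverse sheaf supported on one of the polar subsets of \cite{NY}.

\subsection{Fourier transforms of orbits}
Let $d(X)$ denote the valuation of the discriminant of $X\in\kg(F)$. Suppose that $X$ is regular semisimple with centralizer $\kt$, and let $b$ be larger than all its root valuations. Let $\iota:O_{X,b}\hookrightarrow\cL\kg$ be the locus of elements having the characteristic polynomial of an element of $X+\kt_b$, where $\kt_b$ is the Moy--Prasad lattice. The complex
\[
\cM_{X,b}=\iota_*\,\omega_{O_{X,b}}[2d(X)-2\dim\kt_b]
\]
is the analogue of the orbital integral at $X$, averaged over $X+\kt_b$. Here $\dim\kt_b$ is the dimension relative to $\kt_0$. We write $\widehat K=\Phi(K)[-\dim G]$.

\begin{thm}\label{B}
For all $X$ and $b$ as above, and every regular semisimple $Y\in\kg(F)$, the $!$-fiber of $\widehat\cM_{X,b}$ at $Y$ lies in degrees $\ge-d(X)-d(Y)-C$.
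\end{thm}

Harish-Chandra proved that the Fourier transform of a $p$-adic orbital integral is a locally integrable function, locally bounded by a multiple of $|\mathrm{disc}(Y)|^{-1/2}$ \cite{HC}. Theorems \ref{A} and \ref{B} give cohomological counterparts of these two statements, uniformly in $X$ and $Y$.

\subsection{Failure of exactness}

\begin{thm}\label{C}
Let $G$ be almost simple and simply connected. Then the constant in Theorem \ref{A} cannot be smaller than $r$. If $r\ge2$, there is a perverse shift of a sheaf $\cM_{X,b}$, with $X$ elliptic, whose image under $\Phi$ is not perverse.
\end{thm}

We do not determine the best value of $C$. Also, the thickening used in Theorem \ref{C} is coarser than that of a polar subset. So we do not decide whether the sheaves of \cite{NY} are exactly perverse.

\subsection{The method}
We compare the size of $\widehat K$ with that of the integrals of $K$, twisted by a linear phase, over Moy--Prasad cosets. One direction is a codimension estimate. For the other, we attach to each $X\in\cL\kg$ a canonical optimal point of a convex subset of the building. This cuts $\cL\kg$ into algebraic families of cosets, and the integrals vanish at all levels but one. At that level they descend to a twisted Levi subgroup. After at most $r$ descents we reach a torus, where Laumon's theorem applies.

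Several ingredients come from $p$-adic harmonic analysis. Moving in the building along a nilpotent leading term is the mechanism of DeBacker's homogeneity theorem \cite{DeB}; see \cite{BeKV} for the use of convexity and \cite{Ya} for a categorical version. Descent to twisted Levi subgroups by stationary phase goes back to Kim--Murnaghan \cite{KM} and Spice \cite{Sp}. The half-depth lattices of \S\ref{descent} are modelled on those of Yu \cite{Yu}. The estimates known for functions do not, however, bound cohomological degrees, and we use none of them.

\section{Moy--Prasad geometry}

This section collects the geometric input. No sheaves appear in it.

\subsection{Twisted Levi subgroups}

\subsubsection{Notation}
Put $N=\dim G$. We write $O(N)$ for a quantity whose absolute value is at most an absolute constant times $N$. The letter $k'$ denotes a variable algebraically closed extension of $k$, and $F'=k'((t))$, with valuation $v$. We fix a nondegenerate invariant symmetric form $\kappa$ on $\kg$ and put
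\[
\langle X,Y\rangle=\operatorname{Res}\,\kappa(X,Y)\,\frac{dt}{t}.
\]

A twisted Levi subgroup is the centralizer of a torus. Let $M\subset G_F$ be one, with root system $R_M$ and semisimple rank $r_M$. We write $\km=\kz(\km)\oplus\km^\circ$, where $\km^\circ$ is the derived algebra, and $X^\circ$ for the second component of $X$. For $X\in\km(F')$ we put
\[
d(X)=d_M(X)=\sum_{\al\in R_M}v(\al(X)),\qquad \operatorname{depth}(X)=\min_{\al\in R_M}v(\al(X)),
\]
where the roots are evaluated on the semisimple part $X_{ss}$. Since $p\nmid|W|$, tori are tame and Jordan decompositions are rational. A maximal torus of $M_{F'}$ can be conjugated so as to be defined over $F$, together with all twisted Levi subgroups containing it.

A dimension function assigns integers to the lattices of an $F$-vector space, so that $\dim V-\dim\La=\dim_k(V/\La)$ for $\La\subset V$. We normalize these by $\dim\kg[[t]]=0$, by $\dim\kt_0=0$ for tori, and by giving some parahoric subalgebra dimension $0$ for the other $\km$. As $\det\Ad=1$, they are invariant under the loop groups.

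\subsubsection{Leading terms}
We regard the enlarged building $\cB(H)$ of a twisted Levi subgroup $H$ over $F'$ as a convex subset of $\cB(G)$. A point $z\in\cB(H)$ defines a valuation $v_z$ and lattices $\kh_{z,a}=\{v_z\ge a\}$, $\kh_{z,a+}=\{v_z>a\}$. The function $z\mapsto v_z(X)$ is concave along geodesics. The annihilator of $\kh_{z,a+}$ in $\kh$ is $\kh_{z,-a}$.

Let $T$ be a maximal torus and $z\in\cB(T)$. We can realize $\kg(F')$ inside $\kg(k'((t^{1/m})))$ as the fixed points of the Galois action, twisted by a finite order lift of the element of $W$ attached to $T$. The grading by powers of $t$, shifted by a real cocharacter of $T$, then splits the filtration at $z$. This grading is compatible with the bracket, with $\kappa$, and with all twisted Levi subalgebras containing $\kt$. For $X\in\kg_{z,a}$ we denote by $\bar X$ its homogeneous component of degree $a$.

The Jordan components of a homogeneous element are homogeneous. If $\bar X\in\kh$, then $z\in\cB(Z_H(\bar X_{ss}))$ (cf.\ \cite[\S2]{KM}): over an extension for which $z$ is special, $\bar X_{ss}$ is $t^a$ times a constant semisimple element. An element $X\in\km^\circ_{z,a}$ has depth $>a$ if $\bar X$ is nilpotent, and depth $a$ otherwise.

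\begin{lem}\label{move}
Let $H$ be a twisted Levi subgroup over $F'$.
\begin{enumerate}
\item[(i)] If $Y\in\kh$ and $Y_{ss}\in\kt_b$ for a maximal torus $T\subset H$, then $Y\in\kh_{z,b}$ for some $z\in\cB(H)$.
\item[(ii)] Let $z\in\cB(H)$, $X\in\kg_{z,a}$ and $Y\in\kh^\circ_{z,b}$. Suppose that $\bar X$ is a nilpotent element of $\kh$ and that $[\bar X,\bar Y]=0$. Then there is $z'\in\cB(H)$ with $v_{z'}(X)>a$ and $v_{z'}(Y)\ge b$.
\end{enumerate}
\end{lem}

\begin{proof}
A nilpotent element has an associated cocharacter defined over $F'$ \cite{McN}. For this cocharacter the element has weight $2$, and its centralizer has weights $\ge0$ \cite[\S5]{Ja}.

(i) We have $v_z(Y_{ss})\ge b$ on the whole of $\cB(Z_H(Y_{ss}))$. Move $z$ far enough along a cocharacter of $Z_H(Y_{ss})$ associated with $Y-Y_{ss}$.

(ii) Let $\lambda$ be associated with $\bar X$, and write $\bar Y=Y_0+Y_{>0}$ according to its weights. The element $Y_0\in\kh^\circ$ has the same eigenvalues as $\bar Y$. By (i), there is $z_1\in\cB(Z_H(\lambda))$ with $v_{z_1}(Y_0)\ge b$. After translating $z_1$ along $\lambda$, we have $v_{z_1}(\bar X)>a$ and $v_{z_1}(\bar Y)\ge b$. By concavity, these inequalities hold on $(z,z_1]$. Near $z$, the elements $X-\bar X$ and $Y-\bar Y$ still have valuations $>a$ and $>b$.
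\end{proof}

\subsection{Tubes}

\subsubsection{The quasi-exponential}
As $p$ is very good, the formal completions of $\kg$ at $0$ and of $G$ at $1$ are $G$-equivariantly isomorphic, by a map whose differential is the identity \cite[9.3]{BR}. This map converges to an isomorphism $\qexp:\kg_{z,0+}\to G_{z,0+}$ (cf.\ \cite[App.~C]{BeKV}). By equivariance, it sends $\km_{z,0+}$ into $\cL M$.

Differentiating the equivariance of $\qexp$ in the direction $Y$ gives
\begin{equation}\label{series}
\Ad(\qexp u)^{\pm1}\,Y=Y\pm[u,Y]+\sum_{n\ge1}A_n^\pm(u)\,[u,Y].
\end{equation}
Here the $A_n^\pm:\kg\to\operatorname{End}(\kg)$ are equivariant polynomial maps over $k$, homogeneous of degree $n$.

\subsubsection{Weighted valuations}
Let $T\subset M$ be a maximal torus and $z\in\cB(T)$. A \emph{weight} is a Galois-invariant even function $\mu:R_M\cup\{0\}\to\mathbb R_{\ge0}$ with $\mu(0)=0$, such that $\mu(\al)\le\max_i\mu(\al_i)$ whenever $\al=\sum\al_i$. It defines a valuation
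\[
w(x)=\min_\al\bigl(v_z(x_\al)-\mu(\al)\bigr),
\]
where the $x_\al$ are the root components of $x$ over a splitting field. The weight $\mu=0$ gives $v_z$. Looking at monomials in root coordinates, we find
\begin{equation}\label{submult}
w([u,x])\ge w(u)+w(x),\qquad w(A_n^\pm(u)x)\ge n\,w(u)+w(x),
\end{equation}
and likewise for the polarizations of $A_n^\pm$.

\begin{lem}\label{tube}
Let $T\subset L\subset M$ be a twisted Levi subgroup, and write $\km=\kl\oplus\kl^\perp$. Let $V$ be the sum of $\{x\in\km^\circ: w(x)\ge c\}$ and a lattice in $\kz(\km)$. Let $Y\in\kl$. Suppose that $\ad Y$ is invertible on $\kl^\perp$, and that for some $\epsilon>0$,
\[
w(\ad(Y)^{-1}x)\ge w(x)-c+\epsilon\qquad(x\in\kl^\perp).
\]
Then the map
\[
(V\cap\kl^\perp)\times(V\cap\kl)\longrightarrow Y+V,\qquad (x,y)\longmapsto\Ad(\qexp u)(Y+y),\quad u=-\ad(Y)^{-1}x,
\]
is an isomorphism of schemes which preserves codimensions. The same holds for a family of elements $Y$.
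\end{lem}

\begin{proof}
We have $[u,Y]=x$. By \eqref{series}, the image of $(x,y)$ is
\[
Y+x+y+[u,y]+\sum_{n\ge1}A_n^+(u)(x+[u,y]).
\]
By \eqref{submult}, changing $(x,y)$ by an element of valuation $\ge c'$ changes the nonlinear terms by an element of valuation $\ge c'+\epsilon$. So the map is unipotent triangular for the filtration by $w$.
\end{proof}

With $w=v_z$, the lemma applies when $Y\in\kz(\kl)$ and $v(\al(Y))<c$ for all $\al\in R_M\setminus R_L$. It applies to a family of such elements over a reduced base, provided that these valuations are constant.

\subsection{Dimension estimates}

\subsubsection{Cylinders}
A \emph{cylinder} is a scheme of finite presentation over a lattice. A cylinder in $\cL\km$ means a locally closed subscheme of finite presentation of a lattice in $\km$. Every cylinder has the form $Z_0\times\La$, with $Z_0$ of finite type and $\La$ a lattice. A \emph{finite point} is the generic point of an irreducible locally closed subset of finite presentation. It has a dimension in $\mathbb Z$, where $\La$ counts for $\dim\La$. The finite points of $\cL\km$ are regular semisimple.

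We use two known facts about $G$. Let $I$ be an Iwahori subgroup and $\kc$ the Chevalley space.
\begin{itemize}
\item The affine Springer fiber of a compact regular semisimple element $x$ has dimension at most $d(x)/2$ \cite{Bez,BKV}.
\item The map $\Lie(I)\to\cL^+\kc$ is flat \cite[3.4.8]{BKV}. For each root valuation stratum, the map $\kt_{w,\mathbf r}\to\kc_{w,\mathbf r}$ is finite \'etale, and $\codim\kc_{w,\mathbf r}\ge\codim\kt_{w,\mathbf r}+d/2$ \cite{GKM}, \cite[3.3.4, 3.4.2]{BKV}.
\end{itemize}

\begin{lem}\label{dim}
Let $H$ be a twisted Levi subgroup over $F'$, $z\in\cB(H)$ and $b\in\mathbb R$. For $x\in\kh$ put $e(x)=\sum_{\al\in R_H}(v(\al(x))-b)$.
\begin{enumerate}
\item[(i)] Let $x\in\kh^\circ$ be regular semisimple. In the orbit of $z$ under the neutral component of $\cL H$, the locus of the $z'$ with $v_{z'}(x)\ge b$ has dimension at most $e(x)/2+O(N)$.
\item[(ii)] Let $\kb\subset\kz(\kh)$ be a lattice and $x$ a finite point of $V=\kb\oplus\kh^\circ_{z,b}$. Conjugate $x$ into a Cartan subalgebra $\kt\subset\kh$ defined over $F'$, and let $a(x)\ge0$ be the codimension of the resulting point in $\kb\oplus(\kt\cap\kh^\circ)_b$. Then
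\[
\codim_Vx\ge a(x)+e(x)/2-O(N).
\]
\end{enumerate}
\end{lem}

\begin{proof}
After multiplying by a power of $t$, we may assume $1\le b<2$. The choice of $\kb$ plays no role, so we take $\kb=\kz(\kh)_b$. A general element $\zeta\in\kz(\kh)_0$ satisfies $0\le v(\al(\zeta))<1$ for all $\al\in R_G\setminus R_H$. Hence $d_G(\zeta+x)=e(x)+O(N)$.

(i) The locus injects into the parahoric affine Springer fiber of $\zeta+x$ for $G$. The latter is the image of the Iwahori affine Springer fiber.

(ii) By Lemma \ref{tube}, $x$ gives a finite point $\tilde x$ of $\zeta+\kg_{z,b}$, of the same codimension and conjugate to $\zeta+x$. The set $t(\zeta+\kg_{z,b})$ has codimension $O(N)$ in an Iwahori subalgebra. Apply the second fact above to $t\tilde x$.
\end{proof}

\section{Sheaves on loop Lie algebras}

Here we set up the integrals that will be estimated, and define $\Phi$ and the $t$-structure. We use the categories $\cD(-)$ of ind-constructible $\bql$-complexes of \cite[\S5]{BKV}. \emph{Restrictions and fibers are always $!$-pullbacks.} Fibers at geometric points are taken after extension of scalars. Tate twists are omitted.

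\subsection{Integrals}

\subsubsection{The order of a complex}
For a complex of vector spaces $A$, let $\ord A$ be the infimum of the degrees in which it has nonzero cohomology. One may think of $\ord A\ge n$ as the analogue of a bound $q^{-n/2}$.

Let $Z$ be a cylinder. A \emph{test sheaf} on $Z$ is an object $\pi^!\cE_0[-2\dim\La]$, where $\pi:Z=Z_0\times\La\to Z_0$ is a presentation and $\cE_0$ is a constructible sheaf in degree $0$. Taking $\cE_0=\bql$ gives the constant sheaf $\mathbf 1_Z$. For $K\in\cD(Z)$ we put
\[
\int_ZK=\RHom(\mathbf 1_Z,K),\qquad \ord_ZK=\inf_{\cE}\,\ord\RHom(\cE,K),
\]
where $\cE$ runs through the test sheaves. For example, $\int_\La\omega=\bql[2\dim\La]$. The condition $\ord_ZK\ge n$ is stable under extensions, limits, filtered colimits and twists by rank one local systems.

\begin{lem}\label{ord}
\begin{enumerate}
\item[(i)] Let $f:Z'\to Z$ be of finite presentation. Then $\ord_Zf_*K'\ge\ord_{Z'}K'$. If $f$ is quasi-finite and surjective, for example a finite stratification, then $\ord_ZK=\ord_{Z'}f^!K$.
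\item[(ii)] If $K$ is pulled back from a scheme of finite type, then
\[
\ord_ZK\ge\inf_x\,(\ord K_x-2\dim x),
\]
where $x$ runs through the finite points of $Z$. In particular, $K=0$ if all its fibers vanish.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The functor $f^*$ preserves test sheaves, and so does $f_!$ if $f$ is quasi-finite. Every test sheaf is an extension of test sheaves on the strata of a given stratification. If $f$ is quasi-finite and surjective, then over suitable strata it is finite \'etale up to a universal homeomorphism. There $\cE$ is a summand of $f_!f^*\cE$.

(ii) This reduces to a scheme of finite type. There it is the usual estimate given by the filtration by dimension of supports.
\end{proof}

\subsubsection{Relative integrals}
Let $V\subset\km$ be a lattice, $\iota:A\hookrightarrow V\times Z$ a locally closed cylinder, and $\pi:V\times Z\to Z$ the projection. We put
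\[
\int_{A/Z}K=\pi_*\iota_*\iota^!K[2\dim V]\in\cD(Z),
\]
where $\pi_*$ is right adjoint to $\pi^!$. This does not depend on $V$, and it commutes with pullback in $Z$. A closed subcylinder $A'\subset A$ gives a triangle $\int_{A'/Z}\to\int_{A/Z}\to\int_{(A\setminus A')/Z}$.

If $\Omega$ is an increasing union of closed cylinders $A_i$, we put $\int_{\Omega/Z}=\colim_i\int_{A_i/Z}$. This depends only on the set of points of $\Omega$, because cylinders are compact in the constructible topology.

\subsection{The Fourier transform}\label{fourier}
Fix a nontrivial character $\psi$ of $\mathbb F_p$. We denote by $\psi(f)$ the Artin--Schreier local system of a function $f$, and put $\psi_Y=\psi(\langle-,Y\rangle)$.

The category $\cD(\cL\km)$ is the colimit of the categories $\cD(V/\La)$, over pairs of lattices, along closed direct images and smooth pullbacks. Deligne's transform exchanges these two kinds of functors \cite{La}. It therefore gives an equivalence $K\mapsto\widehat K$ of $\cD(\cL\km)$ (cf.\ \cite[\S5]{Be}, \cite[\S3]{NY}). For a cylinder $Z$ and a map $Y:Z\to\cL\km$, we have
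\begin{equation}\label{ft}
Y^!\widehat K=\int_{(\cL\km\times Z)/Z}(K\boxtimes\omega_Z)\otimes\psi_Y .
\end{equation}
For a lattice $\La$ and $X,\g\in\km(F')$, Fourier inversion gives
\begin{equation}\label{inv}
\int_{X+\La}K\otimes\psi_\g\simeq\Bigl(\int_{\g+\La^\perp}\widehat K\otimes\psi_{-X}\Bigr)[-2\dim\La^\perp].
\end{equation}

The same construction applies over an affine base $S$ to a Tate bundle with a dimension function. It is natural in such pairs and commutes with pullback in $S$. Since our dimension function is invariant, the construction applies to the adjoint bundle of any $\cL G$-torsor. Taking the limit over $S\to B\cL G$, we obtain an autoequivalence of $\cD([\cL\kg/\cL G])$. We let $\Phi$ be this autoequivalence shifted by $[N]$. On underlying sheaves, $\Phi(K)=\widehat K[N]$, and $\Phi^{-1}$ is given by the same formula with $\psi^{-1}$.

Our estimates concern only the underlying sheaves. We call $K\in\cD(\cL\km)$ \emph{invariant} if its pullbacks to $\cL M\times\cL\km$ by the action and by the projection are isomorphic. In that case $\widehat K$ is invariant too.

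\subsection{The $t$-structure}\label{tstr}
Let $j_D$ be the inclusion of the open locus $\{d\le D\}$ in $\cL\km$. For $K\in\cD(\cL\km)$, $n\in\mathbb R$ and $\theta\in\{0,1\}$, consider the following conditions.
\begin{itemize}
\item[$(\mathrm R)$] The map $K\to\lim_Dj_{D*}j_D^!K$ is an isomorphism.
\item[$(\mathrm P_n^\theta)$] For every maximal torus $T\subset M$ over $F$, and every cylinder $Z\subset\cL\kt$ on which the root valuations are finite and constant,
\[
\ord_Z(K|_Z)\ge n-d(Z)-\theta\dim Z .
\]
\end{itemize}
The value $\theta=1$ will give Theorem \ref{A}, and the value $\theta=0$ will give Theorem \ref{B}.

\begin{defi}
An object of $\cD([\cL\kg/\cL G])$ lies in $\pD^{\ge n}$ if its underlying sheaf satisfies $(\mathrm R)$ and $(\mathrm P^1_n)$. The category $\pD^{\le n}$ is the left orthogonal of $\pD^{\ge n+1}$.
\end{defi}

Let us compare this with \cite{BKV}. There one requires $K|_S\in\pD^{\ge-\nu}(S)$ on each stratum $S=\kt_{w,\mathbf r}$. Here $\omega_S$ is perverse, and $\nu=d(S)+\codim S=d(S)-\dim S$ (see \cite[\S3.2]{Bo}). The category $\pD^{\le0}(S)$ is generated by the objects $\cE[\dim Z+\dim S]$, with $\cE$ a test sheaf on a cylinder $Z\subset S$. So the requirement of \cite{BKV} is exactly $(\mathrm P^1_0)$ on the compact strata.

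Let $Z$ be as in $(\mathrm P^\theta_n)$, let $z\in\cB(T)$, and take $b$ large. Put $\widetilde Z=Z+\km_{z,b}$ and $\delta=\dim\km_{z,b}-\dim\kt_b$. Lemma \ref{tube} identifies $\widetilde Z$ with $Z\times\kt^\perp_{z,b}$, in such a way that each point is conjugate to its projection to $Z$. Hence, for $K$ invariant and $\cE$ a test sheaf on $Z$,
\begin{equation}\label{tubeint}
\RHom(\cE,K|_Z)\simeq\RHom(\widetilde\cE,K)[-2\delta],
\end{equation}
where $\widetilde\cE$ is the corresponding test sheaf on $\widetilde Z$.

It follows that we have indeed defined a $t$-structure. By \eqref{tubeint}, the condition $(\mathrm P^1_n)$ is right orthogonality to a set of objects of $\cD(\cL\kg)$. The condition $(\mathrm R)$ is right orthogonality to the sheaves that vanish on $\cL\kg_\bullet$. The forgetful functor has a left adjoint, given by $\cL^+G$-averaging followed by an ind-proper direct image. So \cite[1.4.4.11]{Lur} applies.

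\section{Integrals over balls}

This section contains the three estimates that make up one step of the induction. We fix $\theta$, a twisted Levi subgroup $M\subset G_F$, and an invariant object $K\in\cD(\cL\km)$ defined over $k$.

\subsection{Two ways to measure $\widehat K$}

\subsubsection{On cylinders}
Let $x$ be a regular semisimple geometric point of $\cL\km$. Conjugate it into a Cartan subalgebra $\kt$ defined over $F$. Its \emph{eigenvalue dimension} is the nonincreasing limit
\[
\ed(x)=\lim_{c\to\infty}\bigl(\trdeg_k(x\bmod\kt_c)+\dim\kt_c\bigr).
\]
The transcendence degree is always taken over $k$, even when we work over $k'$. For a cylinder $Z\subset\cL\km_{k'}$, put
\[
\|Z\|=\sup_x\bigl(2\dim x+d(x)-\theta\ed(x)\bigr),
\]
where $x$ runs through the finite points of $Z$ and $\dim x$ is taken over $k'$. Our first condition is:
\begin{itemize}
\item[$(\mathrm Q_n)$] For all $k'$ and all cylinders $Z\subset\cL\km_{k'}$, we have $\ord_Z\widehat K\ge n-\|Z\|$.
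\end{itemize}

\subsubsection{On balls}
Fix a lattice $\ka\subset\kz(\km)$ over $k$ and a rational number $s$. Put $b=-s$. A \emph{ball of level $a$} is a coset of a lattice $\ka\oplus\km^\circ_{z,a+}$.

A \emph{datum} over $k'$ is a triple $(H,\g,z)$, where $H\subset M_{F'}$ is a twisted Levi subgroup, $z\in\cB(H)$, and $\g\in\kz(\kh)$ satisfies $v(\al(\g))<b$ for all $\al\in R_M\setminus R_H$. To a datum we attach
\[
\La=\ka\oplus\km^\circ_{z,s+},\qquad d_b(\g)=\sum_{\al\in R_M}\min(v(\al(\g)),b),\qquad \ed_b(\g)=\tau(\g)+\dim\ka^\perp-b\,r_M .
\]
Here $\tau(\g)$ is the transcendence degree over $k$ of the class of $\g$ modulo $\ka^\perp\oplus(\kt\cap\km^\circ)_b$, once a maximal torus $T\subset H$ has been conjugated so as to be defined over $F$. It does not depend on $T$, since this class amounts to the central part of $\g$ modulo $\ka^\perp$ and the terms of degree $<b$ of the $\al(\g)$. The lattice just written has dimension $\dim\ka^\perp-b\,r_M+O(N)$.

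Our second condition, for a datum and an element $X\in\km(F')$, is
\begin{equation}\tag{$\mathrm W_n$}
\ord\int_{X+\La}K\otimes\psi_\g\ \ge\ n-d_b(\g)+\theta\ed_b(\g).
\end{equation}

\begin{prop}\label{QW}
If $(\mathrm Q_n)$ holds, then $(\mathrm W_{n-O(N)})$ holds for all $\ka$, all $s$, all data and all $X$.
\end{prop}

\begin{proof}
By \eqref{inv}, it suffices to show that
\[
\|\g+\La^\perp\|\le2\dim\La^\perp+d_b(\g)-\theta\ed_b(\g)+O(N).
\]
We have $\La^\perp=\ka^\perp\oplus\km^\circ_{z,b}$. By Lemma \ref{tube}, a finite point $x$ of $\g+\La^\perp$ is conjugate to $\g+x'$, where $x'$ is a finite point of $\La^\perp\cap\kh$ with $\codim x'\le\codim x$. Put $a=a(x')$ and $e=e(x')$. By Lemma \ref{dim}(ii) and additivity of transcendence degrees,
\[
\dim x\le\dim\La^\perp-a-e/2+O(N),\qquad d(x)=d_b(\g)+e,\qquad\ed(x)\ge\ed_b(\g)-a-O(N).
\]
The claim follows, since $(\theta-2)a\le0$.
\end{proof}

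\subsection{Vanishing}

\begin{lem}\label{van}
Let $A$ be a coset of a lattice and let $Y\in\km(F')$. Suppose that there is a morphism $\mathbb A^1\to\cL M$, $\xi\mapsto g_\xi$, such that the $g_\xi$ preserve $A$ and $\langle X,\Ad(g_\xi)Y-Y\rangle=\xi$ for all $X\in A$. Then $\int_AK\otimes\psi_Y=0$.
\end{lem}

\begin{proof}
Call the integral $J$. The automorphism $(\xi,X)\mapsto(\xi,\Ad(g_\xi)^{-1}X)$ of $\mathbb A^1\times A$ preserves $\omega\boxtimes K$ up to isomorphism, and adds $\xi$ to the phase. So $J\otimes\omega_{\mathbb A^1}\simeq J\otimes\omega_{\mathbb A^1}\otimes\psi(\xi)$. Taking cohomology over $\mathbb A^1$ gives $J=0$.
\end{proof}

\begin{cor}\label{van2}
Let $(H,\g,z)$ be a datum, $Y=\g+Y_H$ with $Y_H\in\kh^\circ_{z,b}$, and $X\in\km^\circ_{z,a}$ with $a\le s$. The integral of $K\otimes\psi_Y$ over the ball of level $a$ around $X$ vanishes in each of the following cases:
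\begin{enumerate}
\item[(i)] $\bar X\notin\kh$;
\item[(ii)] $a<s$, $\bar X\in\kh$ and $[\bar X,\bar Y_H]\ne0$.
\end{enumerate}
\end{cor}

\begin{proof}
It suffices to find $u\in\km_{z,0+}$ with $[u,Y]\in\km_{z,-a}$ and $\langle X,[u,Y]\rangle=1$. Indeed, by \eqref{series}, Lemma \ref{van} then applies to $g_\xi=\qexp(\xi u)$.

In case (i), choose $y\in\kh^\perp_{z,-a}$ with $\langle X,y\rangle=1$, and put $u=-\ad(Y)^{-1}y$. Then $v_z(u)>-a-b\ge0$. In case (ii), a suitable $u$ exists in $\kh_{z,s-a}$ by nondegeneracy of the pairing.
\end{proof}

\subsection{From balls to cylinders}

\begin{prop}\label{WQ}
Suppose that $K$ is supported on the closed locus where the central part lies in $\ka$ and the depth is at least $s$. Suppose that $(\mathrm W_n)$ holds for all data and all $X\in\km^\circ_{z,s}$. Then $(\mathrm Q_{n-O(N)})$ holds.
\end{prop}

\begin{proof}
Let $Y:Z\hookrightarrow\cL\km_{k'}$ be a cylinder.

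\emph{Step 1: a normal form.} By Lemma \ref{ord}(i) and the invariance of $\widehat K$, we may pass to the components of a quasi-finite cover of $Z$ and conjugate $Y$ by a map $Z\to\cL M$. We claim that in this way we can achieve
\begin{equation}\label{normal}
Y=\g+Y_H,\qquad \g\in\kz(\kh),\qquad Y_H\in\kh^\circ_{z_0,b},
\end{equation}
where $H$ and $z_0\in\cB(H)$ are fixed, and $v(\al(\g))$ is constant and $<b$ for $\al\notin R_H$.

At a geometric point, the roots with $v(\al(Y_{ss}))\ge b$ define a twisted Levi subgroup $H$ with $Y\in\kh$, and Lemma \ref{move}(i) provides $z_0$. Up to conjugacy, both can be taken over $F$. Now fix $H$, $z_0$ and the valuations $v(\al(\g))$. Consider the condition on $(g,y)$ that $\Ad(g)^{-1}Y(y)$ have the form \eqref{normal} modulo $\km_{z_0,b}$. For $g$ in a bounded part of $\cL M$, it is locally closed of finite presentation, and depends on $g$ only modulo a congruence subgroup. The images of these loci in $Z$ are constructible and cover $Z$, so finitely many suffice. Each locus has a section after a quasi-finite surjective base change of its image. Finally, Lemma \ref{tube} removes the component in $\kh^\perp_{z_0,b}$. This proves the claim.

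\emph{Step 2: decomposition into balls.} For $a\le s$ and a geometric point $(X,y)$ of $(\ka\times\cL\km^\circ)\times Z$, put
\[
\cB_a(X,y)=\{z\in\cB(H):v_z(Y_H(y))\ge b,\ v_z(X^\circ)\ge a\}.
\]
This set is closed and convex. Let $\Omega_a$ be the locus where it is nonempty. On $\Omega_a$, let $z_a(X,y)$ be its unique point nearest to $z_0$.

Fix an apartment of $\cB(H)$ and an alcove in it whose closure contains $z_0$. Let $I_H$ be the corresponding Iwahori subgroup. In this apartment, $\cB_a(X,y)$ is a polyhedron bounded by hyperplanes from a locally finite arrangement that does not depend on $(X,y)$. So $z_a(X,y)$ is $I_H$-conjugate to the projection of $z_0$ onto an intersection of these hyperplanes. Hence the possible distances from $z_0$ form a discrete set $\rho_0<\rho_1<\cdots$, and finitely many $I_H$-orbits occur at distance $\le\rho_i$.

Let $S_i$ be the union of the closures of these orbits in the relevant partial affine flag varieties. It is projective. All its points are at distance $\le\rho_i$ from $z_0$, because going down in the Bruhat order does not increase this distance. The map
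\[
\widetilde\Omega_{a,i}=\{(z,X,y):z\in S_i\cap\cB_a(X,y)\}\longrightarrow\cL\km\times Z
\]
is proper and of finite presentation. Its image $\Omega_{a,i}$ is thus a closed cylinder, namely the locus where $z_a(X,y)$ is at distance $\le\rho_i$. We have $\Omega_a=\bigcup_i\Omega_{a,i}$. Over $\Omega_{a,i}\setminus\Omega_{a,i-1}$ the map is a universal homeomorphism, by uniqueness of the nearest point.

The germ of $\cB_a(X,y)$ at one of its points $z$ depends on $X$ only modulo $\ka\oplus\km^\circ_{z,a+}$. By convexity, this germ decides whether $z$ is the nearest point. Therefore $\Omega_{a,i}\setminus\Omega_{a,i-1}$ is, up to universal homeomorphism, \emph{a family of balls of level $a$}. Its parameter space $P_{a,i}$ is open in the space of triples $(z,\bar X,y)$, and is of finite presentation over $Z$.

All these balls lie in one lattice $V$, so their integrals depend on $Y$ only modulo $V^\perp$. The complex on $P_{a,i}$ formed by these integrals is thus pulled back from a scheme of finite type, and Lemma \ref{ord}(ii) applies to it.

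\emph{Step 3: only the level $s$ contributes.} In each apartment, maximizing $a$ subject to $\cB_a(X,y)\ne\emptyset$ is a linear programming problem. It involves finitely many possible gradients, and rational constants with bounded denominators. So the largest $a\le s$ with $(X,y)\in\Omega_a$ exists, and belongs to a fixed sequence $s=a_0>a_1>\cdots$ tending to $-\infty$.

Let $a=a_j$ and $a'=a_{j-1}$, with $j\ge1$. By concavity, a point $(z,X,y)$ of $\widetilde\Omega_{a,i}$ lies over $\Omega_{a'}$ if and only if there is a direction at $z$ along which $v(X^\circ)>a$ and $v(Y_H)\ge b$. This condition depends only on $(z,\bar X,y)$. It is closed, because the directions to be tested are parametrized by finitely many flag varieties of the reductive quotient of $H$ at $z$. So $\Omega_{a,i}\cap\Omega_{a'}$ is a closed cylinder. Its complement in $\Omega_{a,i}$ is stratified by families of balls for which $z$ is optimal.

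The integral of $K\otimes\psi_Y$ over each of these balls is zero. If $\bar X$ is not nilpotent, the ball consists of elements of depth $a<s$, where $K$ vanishes. If $\bar X$ is nilpotent, then optimality and Lemma \ref{move}(ii) put us in one of the two cases of Corollary \ref{van2}.

By Lemma \ref{ord}(ii) and a colimit over $i$, the map $\int_{\Omega_{a'}/Z}\to\int_{\Omega_a/Z}$ is an isomorphism. Since $\Omega_a$ contains $(\ka\oplus\km^\circ_{z_0,a})\times Z$, formula \eqref{ft} becomes
\[
Y^!\widehat K\simeq\int_{\Omega_s/Z}(K\boxtimes\omega_Z)\otimes\psi_Y .
\]

\emph{Step 4: the estimate.} By Step 2, this complex is a filtered colimit of extensions of direct images from the $P_{s,i}$. Let $x=(z,\bar X,y)$ be a finite point of $P_{s,i}$. Then $y$ is a finite point of $Z$. Put $e=e(Y_H(y))$, so that $d(y)=d_b(\g)+e$. We have
\[
\dim x\le\dim y+e/2+O(N),\qquad\ed(y)\le\ed_b(\g)+O(N),
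\]
by Lemma \ref{dim}(i) and by the definitions. On the ball attached to $x$, the function $\langle-,Y_H\rangle$ is constant, so $(\mathrm W_n)$ applies to its integral $J_x$. Hence
\[
\ord J_x-2\dim x\ \ge\ n-\bigl(2\dim y+d(y)-\theta\ed(y)\bigr)-O(N)\ \ge\ n-\|Z\|-O(N).
\]
We conclude by Lemma \ref{ord}.
\end{proof}

\subsection{Descent}\label{descent}
Let $(H,\g,z)$ be a datum and let $X\in\kh\cap\km^\circ$ be homogeneous of degree $s$ at $z$. Put
\[
M'=Z_M(X_{ss}),\qquad H'=H\cap M',\qquad m=|R_M\setminus R_{M'}|.
\]
Then $\g\in\kz(\kh')$ and $z\in\cB(H')$. Choose a maximal torus $T\subset H'$ with $z\in\cB(T)$. After conjugation, we may assume that $T$ and $M'$ are defined over $F$.

The triple $(H',\g,z)$ is a datum for $M'$, relative to the central lattice $\ka'=\ka\oplus(\kz(\km')\cap\km^\circ)_{s+}$. Its lattice is $\La\cap\km'$. We denote its invariants by $d'_b(\g)$ and $\ed'_b(\g)$. The lattice of $\kt$ used to define $\tau(\g)$ is the same for $M$ and $M'$, so $\ed'_b(\g)=\ed_b(\g)+O(N)$.

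\begin{prop}\label{desc}
We have
\[
\ord\int_{X+\La}K\otimes\psi_\g\ \ge\ \ord\int_{X+(\La\cap\km')}K|_{\cL\km'}\otimes\psi_\g\ +\ sm-d_b(\g)+d'_b(\g)-O(N).
\]
\end{prop}

\begin{proof}
Put $\mu(\al)=\frac12\max(0,b-v(\al(\g)))$. This is a weight, and so is $\max(0,\mu+c)$ for each $c<0$. Let $w_c$ be the valuation attached to the latter, and put
\[
\La_c=\ka\oplus\{x\in\km^\circ:w_c(x)>s\}.
\]
These lattices equal $\La$ for $c\ll0$ and decrease with $c$, with finitely many jumps. Let $\La_*$ be their value for $c<0$ close to $0$. Write $\km=\bigoplus\km_j$ according to the values $\mu_j$ of $\mu$. On a summand with $\mu_j>0$, the operator $\ad\g$ shifts $v_z$ by exactly $b-2\mu_j$.

\emph{Step 1: we may replace $\La$ by $\La_*$.} Let $c<0$ be a jump, and let $x$ lie in the preceding lattice but not in $\La_c$. Then $w_c(x^\circ)\ge s$. Moreover, some component $x_j$ with $\mu_j+c>0$ satisfies $v_z(x_j)=s+\mu_j+c$. Choose $u\in\km_j$ with $v_z(u)\ge\mu_j-c$ and $\langle x,[u,\g]\rangle=1$.

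We have $w_c(u)\ge-2c>0$, so $g_\xi=\qexp(\xi u)$ preserves $X+x+\La_c$, by \eqref{submult}. The element $[u,\g]$ is orthogonal to $X$ and to $\La_c$. By \eqref{series},
\[
v_z\bigl(\Ad(g_\xi)\g-\g-\xi[u,\g]\bigr)\ge2(\mu_j-c)+b-2\mu_j>b.
\]
So Lemma \ref{van} shows that the integral over $X+x+\La_c$ vanishes. By Lemma \ref{ord}(ii), the integrals over $X+\La$ and $X+\La_*$ agree. The same argument applies inside $\km'$.

\emph{Step 2: separation of variables.} On $\km'^\perp$, the operator $\ad X$ is invertible and shifts $v_z$ by exactly $s$. It preserves each $\km_j$, so it also shifts $w_c$ by exactly $s$. Put $\kv=\La_*\cap\km'^\perp$. Lemma \ref{tube} gives an isomorphism
\[
\kv\times(\La_*\cap\km')\simeq X+\La_*,\qquad(x,y)\mapsto\Ad(\qexp u)(X+y),\quad u=-\ad(X)^{-1}x.
\]
Under it, $K$ is pulled back from the second factor. We claim that
\begin{equation}\label{phase}
\langle y,\ \Ad(\qexp u)^{-1}\g-\g\rangle=0 .
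\end{equation}

We may assume $y\in\km^\circ$, and we expand by \eqref{series}. The linear term vanishes because $[u,\g]\in\km'^\perp$. Before taking the residue, the other terms are $k$-linear combinations of monomials in root coordinates
\[
\al_1(\g)\;y_{\al_0}u_{\al_1}\cdots u_{\al_n},\qquad n\ge2,\quad\sum_i\al_i=0,\quad\al_1\notin R_H.
\]
Such a monomial has valuation
\[
-2\mu(\al_1)+\bigl(v_z(y_{\al_0})-s\bigr)+v_z(u_{\al_1})+\dots+v_z(u_{\al_n}).
\]
Each of the last $n+1\ge3$ summands is positive, and is at least the corresponding $\mu(\al_i)$. Since the $\al_i$ sum to zero, some $i\ne1$ has $\mu(\al_i)\ge\mu(\al_1)$. Two of the summands thus cancel $-2\mu(\al_1)$, and a third makes the total positive. This proves \eqref{phase}.

The phase is therefore $\langle X+y,\g\rangle+q(x)$ for a function $q$ on $\kv$. By the K\"unneth formula, our integral is the tensor product of the integral over $X+(\La_*\cap\km')$ with $\int_\kv\omega\otimes\psi(q)$. Here $\dim\kv=\dim\La_*-\dim(\La_*\cap\km')$. The second factor has order at least
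\[
-2\dim\kv=\sum_{\al\in R_M\setminus R_{M'}}2(s+\mu(\al))+O(N)=sm-d_b(\g)+d'_b(\g)+O(N).\qedhere
\]
\end{proof}

\section{Amplitude of the Fourier transform}

We now assemble these estimates, and then compute the example behind Theorem \ref{C}.

\subsection{The induction}

\begin{prop}\label{main}
There is an absolute constant $c_0$ with the following property. Let $M\subset G_F$ be a twisted Levi subgroup. Let $K\in\cD(\cL\km)$ be invariant, satisfy $(\mathrm P_n^\theta)$, and be equal to $j_{D*}j_D^!K$ for some $D$. Then $(\mathrm Q_{n-c_0(r_M+1)N})$ holds.
\end{prop}

\begin{proof}
We use induction on $r_M$. Suppose first that $M$ is a torus, so that $d=0$.

If $\theta=0$, then $\ord_VK\ge n$ for each lattice $V$, and this persists after extension of scalars. So all the integrals $\int_VK\otimes\psi_Y$ have order $\ge n$. We conclude by \eqref{ft} and Lemma \ref{ord}(ii).

If $\theta=1$, the hypothesis says that $K$ lies in degrees $\ge n$ for the middle perverse $t$-structure in which the $\omega_V[-\dim V]$ are perverse. By $t$-exactness of Deligne's transform \cite[1.3.2.3]{La}, $\widehat K$ lies in degrees $\ge n'=n-O(N)$. It is therefore a filtered colimit of constructible objects in degrees $\ge n'$. The fiber of such an object at $x$ has order $\ge n'+\ed(x)$, and Lemma \ref{ord}(ii) gives $(\mathrm Q_{n'})$.

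Now let $r_M>0$. The conditions $(\mathrm Q)$ are stable under filtered colimits and extensions. The hypotheses on $K$ are stable under $\iota_*\iota^!$, for $\iota$ an invariant locally closed embedding of finite presentation. We exhaust $\cL\km$ by the closed loci of Proposition \ref{WQ}. On each of them, the depth takes finitely many values on $\{d\le D\}$. So we may assume that $K$ is a direct image from the locus where the central part lies in $\ka$, the depth is exactly $s$, and $d\le D$.

By Proposition \ref{WQ}, it suffices to prove $(\mathrm W_{n-c_0r_MN-O(N)})$ for every datum and every $X\in\km^\circ_{z,s}$. We may take $X$ homogeneous. If $X\notin\kh$, the integral vanishes by Corollary \ref{van2}(i). If $X$ is nilpotent, the ball consists of elements of depth $>s$, and the restriction of $K$ to it vanishes.

Otherwise we are in the situation of \S\ref{descent}, with $r_{M'}<r_M$. Let $j'$ be the inclusion of the open subset of $\cL\km'$ where $v(\det(\ad\,|\,\km'^\perp))\le sm$. This subset contains $X+(\La\cap\km')$. Put $K'=j'_*j'^!(K|_{\cL\km'})$.

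The sheaf $K'$ is invariant and defined over $k$. It is a direct image from a locus where $d_M\le D$ and all the roots outside $R_{M'}$ have valuation $s$. There we have $d_M=d_{M'}+sm$. So $K'$ satisfies the hypotheses of the proposition for $M'$, with $n-sm$ in place of $n$. By induction and Proposition \ref{QW},
\[
\ord\int_{X+(\La\cap\km')}K'\otimes\psi_\g\ \ge\ n-sm-c_0r_MN-d'_b(\g)+\theta\ed_b(\g)-O(N).
\]
Proposition \ref{desc} now gives the required inequality. None of the terms $O(N)$ depends on $c_0$, so the induction closes if $c_0$ is large enough.
\end{proof}

\subsection{Proof of Theorems \ref{A} and \ref{B}}
For a torus, the beginning of the preceding proof gives both theorems with $C=0$. We assume $r\ge1$ and put $C_0=c_0(r+1)N$.

\begin{proof}[Proof of Theorem \ref{A}]
Take $\theta=1$ and $K\in\pD^{\ge0}$. Proposition \ref{main} applies to each $j_{D*}j_D^!K$. By $(\mathrm R)$, the sheaf $K$ is their limit, and the Fourier transform preserves limits. Hence
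\begin{equation}\label{final}
\ord_Z\widehat K\ge-C_0-\|Z\|
\end{equation}
for every cylinder $Z\subset\cL\kg$ over $k$.

Let $Z\subset\cL\kt$, $\widetilde Z$ and $\delta$ be as in \eqref{tubeint}. A finite point $x$ of $\widetilde Z$ satisfies $\dim x\le\ed(x)+\delta$ and $\ed(x)\le\dim Z$. So $\|\widetilde Z\|\le2\delta+d(Z)+\dim Z$. By \eqref{tubeint} and \eqref{final}, $\widehat K$ satisfies $(\mathrm P^1_{-C_0})$.

To prove $(\mathrm R)$, fix a lattice $V=\kg_{z,b}$ and put $Z_D=V\cap\{d>D\}$. By Lemma \ref{dim}(ii), the finite points of $V$ satisfy
\[
2\dim x+d(x)-\ed(x)\le c(V)-a(x)
\]
for some constant $c(V)$. On $Z_D$, some root has valuation $>D/|R_G|$, so $a(x)$ tends to infinity with $D$, uniformly in $x$. By \eqref{final}, $\ord_{Z_D}\widehat K\to\infty$.

Let $i_D$ be the inclusion of $\{d>D\}$. For every compact object $\cE$ of $\cD(\cL\kg)$, the order of $\RHom(\cE,i_{D*}i_D^!\widehat K)$ therefore tends to infinity. So $\lim_Di_{D*}i_D^!\widehat K=0$, which is $(\mathrm R)$.

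This proves the first inclusion with $C=C_0+N$. It holds equally for $\psi^{-1}$, that is, for $\Phi^{-1}$. If $K\in\pD^{\le0}$ and $L\in\pD^{\ge C+1}$, then
\[
\operatorname{Hom}(\Phi K,L)=\operatorname{Hom}(K,\Phi^{-1}L)=0,
\]
which is the second inclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Take $\theta=0$. The locus $O_{X,b}$ lies in $\{d=d(X)\}$. It meets each Cartan subalgebra in finitely many cosets, of dimension $\dim\kt_b$. So $\cM_{X,b}$ has order $\ge-2d(X)$ on every cylinder in a Cartan subalgebra, and it satisfies $(\mathrm P^0_{-d(X)})$. The fiber of its transform at $Y$ is
\[
\colim_\La\Bigl(\int_{Y+\La}\widehat\cM_{X,b}\Bigr)[-2\dim\La],
\]
taken over shrinking lattices $\La$. For $\La$ small we have $\|Y+\La\|=2\dim\La+d(Y)$. We conclude by Proposition \ref{main}.
\end{proof}

\subsection{An example at a Coxeter slope}
Let $G$ be almost simple and simply connected, and write $R=R_G$. Then $|R|=rh$ and $N=|R|+r$. Let $z$ be the barycenter of the alcove of $I\subset\cL^+G$, and put $s=-1+1/h$ and $b=-s$.

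The space $\kg_{z,s}/\kg_{z,s+}$ is $t^{-1}$ times the sum of the $r+1$ simple affine root spaces. Let $X$ be homogeneous of degree $s$, with all its coordinates nonzero. This is a cyclic element in Kostant's sense. It is regular semisimple, all its root valuations equal $s$, and its centralizer $T$ is a Coxeter torus. Modulo $\mathbb Z$, the filtration of $\kt$ jumps at the exponents of $W$ divided by $h$. So
\[
d(X)=r-|R|,\qquad\dim\kt_{s+}=r-1.
\]

\begin{lem}\label{example}
The sheaf $L=\omega_{t\kC}[N]$ lies in $\pD^{\ge0}$. The complex $\RHom(\omega_{X+\kt_{s+}},\Phi^{-1}L)$ is a line in degree $-d(X)$.
\end{lem}

\begin{proof}
On each lattice $V$, the sheaf $L$ is constructible, and $\dim(V\cap\{d>D\})\to-\infty$. So $(\mathrm R)$ follows from Lemma \ref{ord}(ii). For a Cartan subalgebra $\kt'$, we have $t\kC\cap\cL\kt'=\kt'_1$. A cylinder $Z\subset\kt'_1$ satisfies $\dim Z\le-r$ and $d(Z)\ge|R|$. Hence $\ord_ZL\ge-2\dim Z-N\ge-d(Z)-\dim Z$, which is $(\mathrm P^1_0)$.

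By Lemma \ref{tube} and \eqref{inv}, the complex in question is $\bigl(\int_{\kg_{z,b}}L\otimes\psi_{-X}\bigr)[N]$. We have $\kg_{z,b}/\kg_{z,b+}=\mathbb A^{r+1}$, and $\kg_{z,b+}=t\Lie(I)$ has dimension $-N-|R|/2$.

On $\kg_{z,b}$, a fundamental invariant of degree $n$ has valuation $\ge n-n/h$, hence $\ge n$ if $n<h$. For the unique one of degree $h$, the coefficient of $t^{h-1}$ is a nonzero monomial involving all $r+1$ coordinates. So $t\kC\cap\kg_{z,b}$ is the inverse image of the union $\Delta$ of the coordinate hyperplanes.

The cohomology of $\omega\otimes\psi_{-X}$ vanishes on $\mathbb A^{r+1}$. On $\mathbb G_m^{r+1}$ it is a line in degree $-r-1$. So on $\Delta$ it is a line in degree $-r$. The total degree is
\[
-r+2(N+|R|/2)-2N=|R|-r=-d(X).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Put $Z=\mathbb G_m\cdot X+\kt_{s+}$, a cylinder of dimension $r$. Since $L$ is invariant under scaling, the computation of Lemma \ref{example} is constant in the family $\mathbb G_m\cdot X$. So $\int_Z\Phi^{-1}L$ has order $-d(X)-2r$. If $\Phi^{-1}L\in\pD^{\ge n}$, then $(\mathrm P^1_n)$ forces $n\le-r$. As $L$ is invariant under $-1$, we have $\Phi L\simeq\Phi^{-1}L$ on $\cL\kg$. Thus $C\ge r$.

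Now let $O$ be the thickened orbit of $X+\kt_{s+}$, and put $K=\omega_O[d(X)-r+1]$. The locus $O$ is closed: inside the locus of depth $\ge s$, it is defined by fixing the leading coefficient of the invariant of degree $h$. It is then immediate that $K\in\pD^{\ge0}$.

By \cite[\S4.1]{BKV}, the reduced stack of $[O/\cL G]$ is the quotient of $X+\kt_{s+}$ by $(\cL T)_{\mathrm{red}}$. This group is the product of the center $Z_G$ with a pro-unipotent group. So for every equivariant sheaf $A$,
\[
\RHom(K,A)=\RHom(\omega_{X+\kt_{s+}},A)^{Z_G}[r-1-d(X)].
\]
If $A\in\pD^{\ge0}$, the right side lies in degrees $\ge0$ by $(\mathrm P^1_0)$. Hence $K$ is perverse.

The center acts trivially on $L$, and so on $\Phi^{-1}L$. By Lemma \ref{example}, the complex $\RHom(\Phi K,L)=\RHom(K,\Phi^{-1}L)$ is a line in degree $1-r$. Since $L\in\pD^{\ge0}$, we get $\Phi K\notin\pD^{\le r-2}$. For $r\ge2$, the sheaf $\Phi K$ is therefore not perverse.
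\end{proof}

\end{document}
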